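\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Kbar}{\overline K}
\newcommand{\Xns}{X_{\mathrm{ns}}^+}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{The optimal level in the Frey--Mazur theorem over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a curve of genus $b$. We determine how large $N$ must be for the $N$-torsion representation of a nonisotrivial elliptic curve to determine its $K$-isogeny class. In characteristic zero, with no condition on the reduction, the optimal threshold has order $\sqrt{b\log\log b}$. For a prime $N>20000$, the smallest genus in which the statement fails is exactly the genus of $X_{\mathrm{ns}}^+(N)$. For semistable curves the same order is optimal in all but finitely many positive characteristics, and a linear bound holds in every characteristic.
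\end{abstract}

\section{Introduction}

The Frey--Mazur conjecture, which goes back to \cite{Maz78}, asks whether one Galois module $E[N]$ of large level remembers the isogeny class of $E$. Over function fields the known answers are qualitative. Bakker and Tsimerman proved the conjecture in characteristic zero for primes $N$ beyond a constant depending on the gonality of the base \cite[Thm~2]{BT16}. Composite levels are treated in terms of the genus in the appendix to \cite{CS25}, again without an explicit constant. Sajadi proved it for semistable curves in every characteristic, for $N$ beyond a constant $C(b,p)$ depending on the genus and the characteristic \cite[Thm~1.1]{Saj26}. That constant comes from an ultrafilter argument and is not estimated. In this article we find its true size.

Let $k$ be a field of characteristic exponent $p$, let $B/k$ be a smooth projective geometrically integral curve of genus $b$, and put $K=k(B)$. The level $N$ is always prime to $p$. An \emph{$N$-congruent pair} is a pair of nonisotrivial elliptic curves $E,F/K$ with $E[N]\simeq F[N]$ as $G_K$-modules. It is \emph{exceptional} if $E$ and $F$ are not isogenous over $K$. We write $\varphi$ for Euler's function and $N_0$ for a sufficiently large, effectively computable absolute constant. The nonsplit Cartan curve $\Xns(N)$ is recalled in Section~\ref{sec:twists}.

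\begin{theorem}\label{thm:main}
Let $k$ have characteristic zero, and suppose that there is an exceptional $N$-congruent pair over $K$.
\begin{enumerate}
\item[(i)] If $N$ is a prime and $N>20000$, then
\[
b\ \ge\ g(\Xns(N))=\frac1{24}\Big(N^2-10N+23+6\big(\tfrac{-1}N\big)+4\big(\tfrac{-3}N\big)\Big).
\]
\item[(ii)] If $N\ge N_0$ is arbitrary, then $b\ge N\varphi(N)/5000$.
\end{enumerate}
Conversely, for every $N\ge3$ there is an exceptional pair over $k(\Xns(N))$, and $g(\Xns(N))\le 1+N\varphi(N)/24$.
\end{theorem}

Thus (i) is attained for every such prime, and (ii) is sharp up to the constant. The least possible $C(b,1)$ has order $\sqrt{b\log\log b}$, and for prime levels it is asymptotic to $\sqrt{24b}$. The extremal pairs are quadratic twists. All other pairs need a much larger genus.

\begin{theorem}\label{thm:cubic}
Let $k$ have characteristic zero, and let $E,F$ be an $N$-congruent pair which is not isogenous over $\Kbar$. Let $\ell$ be the least prime not dividing $N$. If $N\ge N_0$, then
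\[
b\ \ge\ \frac{|\SL_2(\Z/N\Z)|}{10^4(\ell+1)^2}.
\]
If $N$ is a prime and $N>20000$, then $b>N^3/300000$.
\end{theorem}

The exponent $3$ is optimal. Indeed, a fixed pair over $\C(t)$ becomes $N$-congruent on a cover of degree at most $|\SL_2(\Z/N\Z)|$ whose branch locus lies in a fixed finite set.

\begin{theorem}\label{thm:charp}
Let $E,F$ be an exceptional $N$-congruent pair of semistable curves, with $N\ge N_0$.
\begin{enumerate}
\item[(i)] In every characteristic, $N\le 768\,b$.
\item[(ii)] There is a constant $p_0(b)$ such that the lower bounds of Theorems \ref{thm:main} and \ref{thm:cubic} hold whenever $p>p_0(b)$.
\end{enumerate}
\end{theorem}

Semistable examples (Proposition~\ref{prop:examples}) show that the least $C(b,p)$ in Sajadi's theorem has order $\sqrt{b\log\log b}$ for $p=1$ and for all $p$ large in terms of $b$. We do not obtain the optimal order in the remaining characteristics, where we have only (i). We also do not treat the dependence on the gonality.

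\subsection{Methods of proof}
Let $X/\Q$ be the compactified moduli curve of pairs $(E,\alpha)$ with $\alpha:(\Z/N\Z)^2\xrightarrow{\sim}E[N]$, and put $\mu=|\SL_2(\Z/N\Z)|/2$. A \emph{correspondence} is a divisor on $X_\C\times X_\C$ with no component contained in a fibre of either projection. It is \emph{non-modular} if none of its components consists of pairs of isogenous curves. A congruent pair which is not isogenous over $\Kbar$ gives such a correspondence, and the main step is the following gap.

\begin{theorem}\label{thm:gap}
Let $N\ge5$ and let $\ell\nmid N$ be a prime. Let $C\ne0$ be a reduced non-modular correspondence, stable under the diagonal action of $\GL_2(\Z/N\Z)$. Then the degree of $C$ over either factor is at least $\mu/(404(\ell+1)^2)$.
\end{theorem}

The Eichler--Shimura relation gives a linear relation of bounded length among Hecke translates of Galois conjugates of $C$, valid on the Jacobian. We show that it fails as an identity of divisors. It therefore produces a function on $X$ of degree comparable to that of $C$, and Abramovich's gonality bound applies.

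The idea of playing Eichler--Shimura against the gonality comes from the work of Kenku and Momose on automorphisms of modular curves \cite{KM88}; see also \cite{DLM22}. There the automorphism must first be shown to descend to a compositum of quadratic fields. We use instead the quartic equation of Frobenius on a product of two curves, which needs no such hypothesis. The stabilizer argument in Lemma~\ref{lem:finite} is modelled on Edixhoven's \cite{Edi98}.

To pass from degree to genus we must show that $B$ rarely meets the singular points of the diagonal quotient surface of \cite{KS98}. This reduction is also the one used in \cite{BT16}, where the estimate is hyperbolic. Once the degree is large, the adjunction formula suffices. In positive characteristic we follow Sajadi's plan of combining Szpiro's inequality with the position of the graph in the skeleton, which builds on \cite{HS88,LY26}. We replace the ultralimit by an explicit theta determinant. For a related explicit method for rational points, see \cite{GG26}.

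\subsection*{Outline}
Section~\ref{sec:corr} proves Theorem~\ref{thm:gap}, and Section~\ref{sec:genus} converts it into a genus bound. Section~\ref{sec:twists} treats pairs which become isogenous over $\Kbar$ and constructs the examples. Section~\ref{sec:charp} deals with positive characteristic. Section~\ref{sec:proof} assembles the proofs.

\section{Correspondences of small degree}\label{sec:corr}

Let $N\ge 5$. The group $\GL_2(\Z/N\Z)$ acts on $X$ over $\Q$ and permutes the geometric components transitively. Each component is a Galois cover of the $j$-line with group $G=\SL_2(\Z/N\Z)/\{\pm1\}$, of order $\mu$. The ramification indices over $1728,0,\infty$ are $2,3,N$. Put $J=\mathrm{Pic}^0(X)$.

\begin{theorem}[\cite{Abr96}, with the bound $\lambda_1\ge975/4096$ of {\cite[App.~2]{Kim03}}]\label{thm:abr}
The complex modular curve of a congruence subgroup of index $m$ in $\PSL_2(\Z)$ has gonality at least $\lambda_1m/24>m/101$. In particular, its genus is at least $m/101-1$.
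\end{theorem}

\begin{lemma}\label{lem:gon}
Let $D^+\ne D^-$ be effective correspondences of degree at most $e$ over each component of the first factor. If they induce the same endomorphism of $J$, then $e\ge\mu/202$.
\end{lemma}

\begin{proof}
Put $D=D^+-D^-$. Take general points $x,x'$ on a component over which $D\neq0$. The divisors $D(x)$ and $D(x')$ are nonzero and have disjoint supports. Their difference is principal, with positive part at most $D^+(x)+D^-(x')$. So some component of $X_\C$ has gonality at most $2e$.
\end{proof}

\subsection{A relation between conjugates}
For a prime $\ell\nmid N$, let $T(E,\alpha)=\sum_\Lambda(E/\Lambda,\alpha\bmod\Lambda)$, summed over the subgroups of order $\ell$. Let $\langle\ell\rangle(E,\alpha)=(E,\ell\alpha)$. These correspondences commute and are defined over $\Q$. Let $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ be an arithmetic Frobenius element at $\ell$.

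Modulo $\ell$ one has $T=\mathrm{Frob}_*+\langle\ell\rangle\mathrm{Frob}^*$; see \cite[Thm~7.9]{Shi71}, and \cite[\S2]{DLM22} for this form. Hence, on the rational Tate module $V$ of $J$ at a prime different from $\ell$,
\begin{equation}\label{eq:ES}
T=\sigma+\ell\langle\ell\rangle\sigma^{-1}.
\end{equation}

\begin{lemma}\label{lem:relation}
Let $C$ be a correspondence over $\overline\Q$ commuting with $\langle\ell\rangle$, and put $C_i=C^{\sigma^i}$. Then
\begin{equation}\label{eq:D}
D=T^2\circ C_0+C_0\circ T^2-T\circ(C_1+C_{-1})\circ T+\ell\langle\ell\rangle\circ(C_2-2C_0+C_{-2})
\end{equation}
acts as zero on $J$.
\end{lemma}

\begin{proof}
Consider the space of endomorphisms of $V$ commuting with $\langle\ell\rangle$. On it, let $L$ and $R$ be left and right multiplication by $\sigma$, and let $z$ be multiplication by $\ell\langle\ell\rangle$. These operators commute. Put $S=LR^{-1}$. If $C$ acts as $u$, then $C_i$ acts as $S^iu$.

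By \eqref{eq:ES}, left and right multiplication by $T$ are $t=L+zL^{-1}$ and $t'=R+zR^{-1}$. Therefore
\[
t-St'=zL^{-1}(1-S^2),\qquad t-S^{-1}t'=L(1-S^{-2}).
\]
Multiplying gives $t^2+t'^2-(S+S^{-1})tt'+z(S^2-2+S^{-2})=0$. Apply this to $u$.
\end{proof}

\subsection{Isogenous points on a curve}

\begin{lemma}\label{lem:finite}
Let $Y,Y'\subset\mathbb A^2_\C$ be irreducible curves. Assume that $Y$ dominates both factors and is not the zero set of a modular polynomial. Then all points $(j(E_0),j(F_0))$ of $Y$ outside a countable set have the following property. The cyclic isogenies $E_0\to E$ such that $(j(E),j(F))\in Y'$ for some $F$ isogenous to $F_0$ have bounded degree.
\end{lemma}

\begin{proof}
Let $\mathcal Y,\mathcal Y'\subset\HH^2$ be irreducible analytic components of the inverse images of $Y,Y'$. Put $\Gamma=\PSL_2(\Z)^2$, and let $H$ be the stabilizer of $\mathcal Y$ in $\PSL_2(\R)^2$. We claim that $[H:H\cap\Gamma]<\infty$.

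The quotient $(H\cap\Gamma)\backslash\mathcal Y$ is birational to $Y$. So it has finite area for the hyperbolic form pulled back from either factor. Each projection of $\mathcal Y$ omits only a discrete subset of $\HH$. Hence both projections of $H\cap\Gamma$ have finite index in $\PSL_2(\Z)$, and are Zariski dense.

The Lie algebra $\mathfrak h$ of $H$ is normalized by $H\cap\Gamma$. So its projections to the factors, and its intersections with them, are $0$ or $\mathfrak{sl}_2(\R)$. A nonzero intersection would make $\mathcal Y$ a fibre of $\HH^2$. Thus $\mathfrak h$ is zero or the graph of an automorphism.

In the second case $\mathcal Y$ is a two-dimensional orbit, and so is the graph of some $g\in\PSL_2(\R)$. Then $g$ conjugates a subgroup of finite index in $\PSL_2(\Z)$ into $\PSL_2(\Z)$. This forces $g\in\PGL_2^+(\Q)$, so $Y$ is modular, a contradiction. Therefore $H$ is discrete. It acts faithfully and properly on $\mathcal Y$ and preserves area, which proves the claim.

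Choose $\tau\in\mathcal Y$ outside the countable sets $\mathcal Y\cap g^{-1}\mathcal Y'$, where $g\in\PGL_2^+(\Q)^2$ and $g\mathcal Y\ne\mathcal Y'$. A pair $(E,F)$ as in the statement gives such a rational element $g=(g_1,g_2)$ with $g\tau\in\mathcal Y'$, and hence with $g\mathcal Y=\mathcal Y'$. By the claim, these $g$ lie in finitely many cosets $g\Gamma$. The degree of $E_0\to E$ is the determinant of the primitive integral matrix representing $g_1$, and this depends only on the coset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By symmetry it is enough to bound the degree $d$ over the first factor. This degree is the same over all components. All endomorphisms of $J_\C$ are defined over $\overline\Q$. If $C$ is not, apply Lemma~\ref{lem:gon} to $C$ and a different conjugate under $\mathrm{Aut}(\C/\overline\Q)$ to get $d\ge\mu/202$. So we may assume that $C$ is defined over a number field.

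Since $T^2\ge(\ell+1)\langle\ell\rangle$, the correspondence \eqref{eq:D} is a difference $D^+-D^-$ of effective correspondences, with $D^-=T\circ(C_1+C_{-1})\circ T$. Both have degree $2(\ell+1)^2d$. By Lemmas \ref{lem:gon} and \ref{lem:relation}, it remains to prove that $D\ne0$.

Suppose that $D=0$. The same identity then holds with $C$ replaced by any $C_i$. Let $\mathcal C$ be the union of the finitely many $C_i$. Choose a point of $C$ whose curves $E_0,F_0$ satisfy Lemma~\ref{lem:finite} for the image of every component of $\mathcal C$, with $j(E_0)$ transcendental. The curves linked to $E_0$ by an isogeny of $\ell$-power degree form an $(\ell+1)$-regular tree. Let $\delta$ be the distance to $E_0$ in this tree.

Consider the points $(x,y)\in\mathcal C$ such that the curve of $x$ is in the tree and the curve of $y$ is isogenous to $F_0$. By Lemma~\ref{lem:finite}, one of them has maximal $\delta(x)=n$. After renumbering, it lies on $C_0$. Choose $x'$ with $\delta(x')=n+2$ and $x\in T^2(x')$. Then $(x',y)$ lies on $C_0\circ T^2$.

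If $(x',y)$ lay on any other term of \eqref{eq:D}, there would be a point $(x'',y'')\in\mathcal C$ of the same kind with $x''=x'$ or $x''\in T(x')$. This is impossible because $\delta(x'')\ge n+1$. So a component of $C_0\circ T^2$ does not cancel, and $D\ne0$.
\end{proof}

\section{From degree to genus}\label{sec:genus}

Let $k=\C$ and $N\ge5$, and let $\ell$ be the least prime not dividing $N$. Let $\iota:E[N]\simeq F[N]$ be a congruence between nonisotrivial curves which are not isogenous over $\Kbar$. The points $((E,\alpha),(F,\iota\alpha))$ sweep out a correspondence as in Theorem~\ref{thm:gap}.

Fixing the Weil pairing of $\alpha$ selects a reduced $G$-stable curve $C\subset X_1\times X_2$, where $X_1,X_2$ are components of $X_\C$. Let $\widetilde C$ be its normalization. The quotient $B_0=\widetilde C/G$ is a connected curve dominated by $B$. Let $d_i$ be the degree of $C\to X_i$, which is also the degree of the $j$-map $j_i:B_0\to\mathbb P^1$. Put
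\[
d=\max(d_1,d_2),\qquad A=404(\ell+1)^2,\qquad Q=\frac{2d^2}\mu+\frac d6 .
\]
Theorem~\ref{thm:gap} gives
\begin{equation}\label{eq:dQ}
d\ge\mu/A,\qquad Q\le(2+A/6)\,d^2/\mu .
\end{equation}
Let $s$ be the number of branch points of $\widetilde C\to B_0$. For a $G$-orbit $O\subset X_1\times X_2$, let $e_O$ be the order of the stabilizer of one of its points.

\begin{lemma}\label{lem:adj}
We have $2b-2\ge(\frac16-\frac1N)d-s$. If $\mathcal O$ is a finite set of orbits, then the number of points of $B_0$ lying over $\mathcal O$ is at most $|\mathcal O|+(Q\sum_{O\in\mathcal O}e_O)^{1/2}$.
\end{lemma}

\begin{proof}
The canonical degree of $X_i$ is $\kappa=\mu(\frac16-\frac1N)$. Riemann--Hurwitz for $\widetilde C\to X_i$ and for $\widetilde C\to B_0$ gives
\[
d\kappa\le\deg K_{\widetilde C}\le\mu(2g(B_0)-2+s).
\]
This proves the first assertion.

The Hodge index theorem gives $C^2\le2d_1d_2$. If $m_P$ is the multiplicity of $C$ at $P$, adjunction gives
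\[
\sum_Pm_P(m_P-1)\le C^2+(d_1+d_2)\kappa-\deg K_{\widetilde C}\le2d^2+d\kappa\le\mu Q .
\]
If $s_O$ points of $B_0$ lie over $O$, then $C$ has at least $s_O$ branches at each of the $\mu/e_O$ points of $O$. Hence $\sum_Os_O(s_O-1)/e_O\le Q$. Now apply Cauchy--Schwarz to the numbers $s_O-1$ with $s_O\geq1$.
\end{proof}

A branch point $v\in B_0$ lies over a pair $(x,y)$ with a nontrivial common stabilizer. Comparing orders and traces shows that $x$ and $y$ lie over the same value $j\in\{1728,0,\infty\}$. We call $v$ \emph{elliptic} in the first two cases and \emph{cuspidal} in the third. For cuspidal $v$, let $n_i(v)$ be the order of the pole of $j_i$.

\begin{lemma}\label{lem:orbits}
Let $1\le L<N$.
\begin{enumerate}
\item[(a)] The elliptic branch points lie over at most $z$ orbits, with $\sum e_O\le2z$. Here $z\le N^{1+o(1)}$, and $z\le N+1$ for prime $N$.
\item[(b)] The cuspidal branch points with $n_1\le L$ lie over at most $L^2N$ orbits.
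\item[(c)] If $N$ is prime, those with $n_1,n_2\le L$ lie over at most $L^2$ orbits.
\end{enumerate}
In (b) and (c) each orbit has $e_O\le N$.
\end{lemma}

\begin{proof}
Since $G$ is transitive on the fibres of $X_1\to\mathbb P^1$, we may fix $x$ and count the possible $y$.

(a) The stabilizer of $x$ has order $e=2$ or $3$. It is generated by the image of a matrix whose centralizer in $\SL_2(\Z/N\Z)$ is the norm-one group of $\Z[i]/N$ or $\Z[\zeta_3]/N$. Let $z$ be the larger of the orders of these two groups. The normalizer of the stabilizer in $G$ has order at most $z$. So the stabilizer fixes at most $z/e$ points $y$.

(b) Let $w\in\widetilde C$ lie over $v$ and over $(x,y)$, and let $e_v$ be the order of its stabilizer. Let $\epsilon_i$ be the ramification index of $\widetilde C\to X_i$ at $w$. Computing the pole of $j_i$ in two ways gives
\begin{equation}\label{eq:ram}
e_vn_i=N\epsilon_i .
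\end{equation}
Thus $c=N/e_v\le L$, and $y$ is fixed by $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ when $x$ is the standard cusp. Cusps correspond to primitive vectors modulo $\pm1$, and this matrix fixes at most $cN$ of them. Sum over $c\le L$.

(c) Now $e_v=N$, so $\epsilon_i=n_i$ and the stabilizer $U$ of $w$ is the full stabilizer of $x$ and of $y$. If $U$ acts on the cotangent line at $w$ by $\eta$, it acts on those at $x$ and $y$ by $\eta^{n_1}$ and $\eta^{n_2}$.

The $(N-1)/2$ cusps fixed by $U$ are permuted transitively by the matrices $\mathrm{diag}(a,a^{-1})$, which raise the character to the power $a^{\pm2}$. So these cusps have distinct characters. Hence $x$ and $(n_1,n_2)$ determine $y$.
\end{proof}

\begin{proposition}\label{prop:genus}
Theorem \ref{thm:cubic} holds for $k=\C$.
\end{proposition}

\begin{proof}
At most $d/L$ cuspidal points have $n_1>L$. Take $L=N^{1/4}$, and recall that $\ell\ll\log N$ and $\mu\gg N^3$. Lemmas \ref{lem:adj} and \ref{lem:orbits} and \eqref{eq:dQ} give
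\[
s\ll\frac dL+L^2N+\frac{\ell Ld}{\sqrt N}\ll\frac{d\log N}{N^{1/4}}.
\]
Thus $b\ge(\frac1{12}-o(1))\mu/A$. The first assertion follows because $2\cdot12\cdot404<10^4$.

Let $N>20000$ be prime. Then $A=3636$, $Q\le608d^2/\mu$, and $N/\mu<5\cdot10^{-9}$. Take $L=34$. At most $2d/35$ cuspidal points have $\max(n_1,n_2)>L$. The other branch points lie over at most $2N$ orbits, with
\[
\sum e_O\le34^2N+2(N+1)\le1159N.
\]
Also $2N<4\cdot10^{-5}d$. Therefore
\[
s\le\frac{2d}{35}+2N+\big(608\cdot1159\cdot5\cdot10^{-9}\big)^{1/2}d<0.117\,d .
\]
It follows that $2b-2>0.049\,d$. Hence $b>0.0245\,\mu/3636>N^3/300000$.
\end{proof}

\section{Twists}\label{sec:twists}

In this section the characteristic is arbitrary. Modular curves of level prime to $p$ have good reduction at $p$ \cite[IV.6.7]{DR73}, so their genus does not depend on the characteristic. The curve $B_{\bar k}$ dominates the modular curve of any open subgroup containing the geometric monodromy of $E$. By Theorem~\ref{thm:abr}, if this monodromy together with $-1$ has index at least $m$ in $\prod_{r\mid N}\SL_2(\Z_r)$, then
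\begin{equation}\label{eq:index}
b\ge m/101-1 .
\end{equation}

\begin{lemma}\label{lem:tracezero}
Let $R=\Z/q\Z$ with $q$ a prime power, and let $\varepsilon$ be the number of square roots of $1$ in $R$. Let $g\in\GL_2(R)$, and let $H\subset\SL_2(R)$ be a subgroup with $\tr(gh)=0$ for all $h\in H$. Then $|H|\le\varepsilon q^2/\varphi(q)$.
\end{lemma}

\begin{proof}
We have $(gh)^2=-\det g=g^2$. So $g$ conjugates each $h$ to $h^{-1}$, and $H$ is abelian. Its span $\mathcal A$ is a commutative algebra inside $\{x:\tr(gx)=0\}$. Modulo scalars, the latter is a free direct summand $W$ of rank two in $M_2(R)/R$.

The commutator map $\bigwedge^2(M_2(R)/R)\to M_2(R)$ is injective, as one checks on elementary matrices. Hence $\mathcal A/R$ is isotropic for the determinant form on $W$, and $|\mathcal A|\le q^2$. Finally, the fibres of the multiplication map $R^\times\times H\to\mathcal A$ have at most $\varepsilon$ elements.
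\end{proof}

\begin{proposition}\label{prop:twist}
Let $E,F$ be an exceptional $N$-congruent pair which is isogenous over $\Kbar$. Then $b\ge N\varphi(N)/4310-1$. If $N>100$ is prime, then $b\ge g(\Xns(N))$.
\end{proposition}

\begin{proof}
The group $\mathrm{Hom}_{\Kbar}(E,F)$ is infinite cyclic, with a generator $f$. The group $G_K$ acts on it by a quadratic character $\chi\ne1$. Choose $g_0$ with $\chi(g_0)=-1$.

Let $q=r^a$ be a prime power exactly dividing $N$. Let $\Gamma_r\subset\SL_2(\Z_r)$ be generated by $-1$ and the image of the geometric Galois group intersected with $\ker\chi$. Since $V_rF\simeq V_rE\otimes\chi$ and $E[q]\simeq F[q]$, we have
\begin{equation}\label{eq:trace}
2\tr(g_0h)\equiv0\pmod q\qquad(h\in\Gamma_r).
\end{equation}
We bound the index $m_r$ of $\Gamma_r$ in $\SL_2(\Z_r)$ in three cases.

\emph{The prime $r$ is odd and does not divide $\deg f$.} Then $E[q]\simeq E[q]\otimes\chi$. So an invertible matrix $\theta$ modulo $q$ commutes with $\ker\chi$ and anticommutes with $g_0$. Its trace is zero, so it generates an \'etale quadratic algebra, which is its own centralizer. The norm-one group of this algebra has order at most $q(1+1/r)$. Hence $m_r\ge q\varphi(q)$.

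\emph{The prime $r$ is odd and divides $\deg f$.} By \eqref{eq:trace} and Lemma~\ref{lem:tracezero}, the image of $\Gamma_r$ modulo $q$ has index at least $\frac12(1-r^{-2})q\varphi(q)$. Choose a basis $e_1,e_2$ of $T_rE$ such that $f$ identifies $T_rF$ with $\langle r^{-n}e_1,e_2\rangle$, where $n\ge1$.

The map $e_1\mapsto e_1+qe_2$, $e_2\mapsto e_2$ is trivial on $T_rE/q$ but not on $T_rF/q$. So it does not belong to $\Gamma_r$. Thus $\Gamma_r$ meets the congruence subgroup of level $q$, which is a pro-$r$ group, in a proper subgroup. Therefore
\begin{equation}\label{eq:extra}
m_r\ge\tfrac r2(1-r^{-2})\,q\varphi(q)\ge q\varphi(q).
\end{equation}

\emph{The prime $r$ is $2$.} Lemma~\ref{lem:tracezero}, applied modulo $q/2$ with $\varepsilon\le4$, gives $m_2\ge\frac3{64}q\varphi(q)$. This is trivially true when $q=2$.

The geometric monodromy together with $-1$ has index at least $\frac12\prod m_r\ge\frac3{128}N\varphi(N)$. The first assertion follows from \eqref{eq:index}.

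Let $N>100$ be prime. If $N\mid\deg f$, then \eqref{eq:index} and \eqref{eq:extra} give
\[
b\ge(N^2-1)(N-1)/404-1>N^2/24 .
\]
Otherwise the monodromy normalizes the Cartan subgroup $\mathbb F_N[\theta]^\times$, so $B_{\bar k}$ dominates $\Xns(N)$ or its split analogue. The genus of the former is given in Theorem~\ref{thm:main}, and that of the latter is $(N^2-8N+11-4(\frac{-3}N))/24$ \cite{Maz77}. The latter is larger.
\end{proof}

Let $\mathfrak o$ be a quadratic order in which every prime divisor of $N\ge3$ is inert. Put $H=(\mathfrak o/N)^\times\subset\GL_2(\Z/N\Z)$, and let $H^+$ be generated by $H$ and conjugation. The curve $\Xns(N)$ is the modular curve of $H^+$. It is geometrically integral because $\det H=(\Z/N\Z)^\times$. Its degree over the $j$-line is $N\varphi(N)/2$, so its genus is at most $1+N\varphi(N)/24$.

\begin{proposition}\label{prop:examples}
There is an exceptional $N$-congruent pair over $k(\Xns(N))$. If $k$ is algebraically closed and $Np$ is odd, there is a semistable one over a curve of genus at most $1+N\varphi(N)$.
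\end{proposition}

\begin{proof}
Let $E$ have the tautological $j$-invariant. Galois acts on $E[N]$ through $H^+$, and the character $\chi$ of $H^+/H$ is nontrivial. The element $\sqrt{\mathrm{disc}\,\mathfrak o}$ is invertible modulo $N$, commutes with $H$, and anticommutes with $H^+\setminus H$. So $E$ is $N$-congruent to its twist $F$ by $\chi$. They are not $K$-isogenous, since $\mathrm{End}_{\Kbar}(E)=\Z$.

For the second assertion, use the compositum of $\Xns(N)$ with the curve of full level $4$, which has degree $12N\varphi(N)$ over the $j$-line. Let $E$ be the universal curve of level $4$, which is semistable. The character $\chi$ remains nontrivial because $N$ is odd. It is unramified, because inertia is unipotent while the elements of $H^+\setminus H$ have trace zero. So $F$ is also semistable.
\end{proof}

\section{Positive characteristic}\label{sec:charp}

Let $k$ be algebraically closed, of any characteristic. Let $E,F/K$ be nonisotrivial semistable curves which are not isogenous over $\Kbar$. Let $n_v,n'_v$ be the orders of their minimal discriminants, and put $d=\sum n_v$ and $d'=\sum n_v'$.

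At a multiplicative place, a Tate uniformization $E(\Kbar_v)=\Kbar_v^\times/q^\Z$ gives the skeleton coordinate $t(z)=\ord_v(z)/n_v\in\R/\Z$. Primes denote the corresponding objects for $F$. We write $|t|$ for the distance from $t$ to $\Z$.

\subsection{A theta determinant}
We normalize $|\cdot|_v=e^{-\ord_v}$ and use Tate's N\'eron functions $\lambda_v$ \cite[Chap.~VI]{Sil94}. At a good place $\lambda_v\ge0$. At a multiplicative place,
\begin{equation}\label{eq:neron}
\lambda_v(z)=-\log|\Theta(z)|_v+\frac{n_v}2B_2\Big(\frac{\ord_vz}{n_v}\Big)\ \ge\ \frac{n_v}2\overline B_2(t(z)).
\end{equation}
Here $\Theta(z)=(1-z)\prod_{i\ge1}(1-q^iz)(1-q^i/z)$, $B_2(t)=t^2-t+\frac16$, and $\overline B_2$ is the periodic extension of $B_2|_{[0,1]}$.

We metrize $\mathcal O(m[0])$ by $\|f(x)\|_v=|f(x)|_ve^{-m\lambda_v(x)}$. These metrics satisfy the product formula at torsion points, where sums over the places of a finite extension are normalized by its degree.

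\begin{lemma}\label{lem:bases}
Let $m\ge2$, and let $f_1,\dots,f_m$ be a $K$-basis of $H^0(E,\mathcal O(m[0]))$. At each place there is a basis $\theta_1,\dots,\theta_m$ over $\Kbar_v$ with the following properties.
\begin{enumerate}
\item[(a)] $\|\theta_i\|_v\le1$ everywhere. At a multiplicative place, $\log\|\theta_i(x)\|_v\le-\frac12mn_v|t(x)-t_i|^2$, where $t_i=\frac12-\frac im$.
\item[(b)] If $A_v$ is the matrix expressing the $f_i$ in terms of the $\theta_i$, then $\sum_v\log|\det A_v|_v\le md/12$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a good place take an integral basis on the smooth model, using the $f_i$ at almost all places.

At a multiplicative place, multiplication by $\Theta^m$ identifies the sections with the series $\sum a_hz^h$ satisfying $a_{h+m}=(-1)^mq^ha_h$. Let $\theta_i$ be a nonzero such series supported on $h\equiv i\pmod m$. Its coefficients have valuation $\frac{n_v}{2m}(h-\frac m2)^2$, up to an additive constant. By \eqref{eq:neron}, after rescaling $\theta_i$, its $h$-th term has logarithmic norm
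\[
-\frac{mn_v}2\Big(\frac{\ord_vz}{n_v}+\frac hm-\frac12\Big)^2 .
\]
This proves (a), and shows that $\|\theta_i(x)\|_v=1$ when $t(x)=t_i$.

In both cases there are points $x_1,\dots,x_m$ with $\|\det\theta_i(x_j)\|_v=1$. In the multiplicative case take $t(x_j)=t_j$. For these points,
\[
\log|\det A_v|_v=\log\|\det f_i(x_j)\|_v .
\]
On $E^m$, the divisor of $\det f_i(x_j)$ is the sum of the diagonals $x_i=x_j$ and the locus $\sum x_j=0$. By uniqueness of N\'eron functions, there are constants $c_v$ with
\[
\log\|\det f_i(x_j)\|_v=c_v-\sum_{i<j}\lambda_v(x_i-x_j)-\lambda_v\Big(\sum_jx_j\Big).
\]
Evaluating at a general tuple of torsion points gives $\sum_vc_v=0$.

The function $\overline B_2$ has nonnegative Fourier coefficients and takes values in $[-\frac1{12},\frac16]$. So \eqref{eq:neron} bounds the right side by $c_v+(m+1)n_v/24$. Summing over $v$ proves (b).
\end{proof}

\begin{proposition}\label{prop:det}
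Let $M\ge4$ be prime to $p$, and let $\psi:E[M]\simeq F[M]$ be $G_K$-equivariant. Let $\Sigma$ be a set of places, multiplicative for both curves, at which $t'(\psi x)=t(x)$ for all $x\in E[M]$. Then
\[
\sum_{v\in\Sigma}\min(n_v,n_v')\le16(d+d')/M .
\]
\end{proposition}

\begin{proof}
Put $m=\lfloor M/2\rfloor$, and let $\Gamma$ be the graph of $\psi$. We first show that no divisor $D$ of $\mathcal O(m[0])\boxtimes\mathcal O(m[0])$ over $\Kbar$ contains $\Gamma$. Note that $D^2=2m^2<M^2$.

Suppose that $\Gamma\subset D$. If a component $Z$ of $D$ is not contained in some translate $D+\gamma$ with $\gamma\in\Gamma$, then $|\Gamma\cap Z|\le Z\cdot D$. If this held for all $Z$, we would get $M^2\le D^2$. So there is a component $Z$ such that the sum $D_0$ of its distinct $\Gamma$-translates satisfies $D_0\le D$.

The divisor $D_0$ descends to $(E\times F)/\Gamma$, so $M^2$ divides $D_0^2$. Effective divisors on an abelian surface are nef, so $0\le D_0^2\le D^2$. Thus $D_0^2=0$, and $Z$ is a translate of an elliptic subgroup. That subgroup is $E\times0$ or $0\times F$, since $E$ and $F$ are not isogenous. It meets $\Gamma$ trivially, so $D$ contains $M^2$ of its translates. This is impossible, as $D$ contains at most $m$.

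We can therefore choose $m^2$ points $(x_h,y_h)\in\Gamma$ such that
\[
\Delta=\det\big(f_i(x_h)f'_j(y_h)\big)_{(i,j),h}\ne0 .
\]
At each place, change to the bases of Lemma~\ref{lem:bases}. This extracts the factor $(\det A_v\det A'_v)^m$, and the remaining determinant has norm at most $1$.

Let $v\in\Sigma$ and put $\nu_v=\min(n_v,n_v')$. Since $\Gamma$ is Galois stable, $t(x_h)=t'(y_h)$ for every embedding of $\Kbar$ into $\Kbar_v$. So every entry in row $(i,j)$ of the remaining determinant has logarithmic norm at most $-\frac14m\nu_v|t_i-t_j|^2$. Moreover $\sum_{i,j}|t_i-t_j|^2\ge m^2/16$. The product formula now gives
\[
0=\sum_v\log\|\Delta\|_v\le\frac{m^2(d+d')}{12}-\frac{m^3}{64}\sum_{v\in\Sigma}\nu_v .
\]
The result follows because $m\ge M/3$.
\end{proof}

\subsection{Bounding the level}

\begin{proposition}\label{prop:linear}
Suppose also that both $j$-maps are separable and that $\iota:E[N]\simeq F[N]$ is a congruence with $N\ge N_0$. Then $d,d'\le24b$ and $N\le768b$.
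\end{proposition}

\begin{proof}
We may assume that $d\ge d'$. Let $v$ be a bad place of $E$. Put $c=\gcd(N,n_v)$ and $M=N/c$, and suppose that $M\ge4$. The following local computation is that of \cite[\S7.2]{Saj26}.

Fix a primitive $N$-th root of unity $\zeta$. A suitable inertia element $\tau$ acts on $E[N]$ by $\tau x-x=\zeta^{n_vNt(x)}$. It acts nontrivially, so $F$ is multiplicative at $v$, and the analogous formula holds on $F[N]$. Comparing the images of $\tau-1$ shows that $\gcd(N,n_v')=c$ and that $\iota$ preserves the subgroup of $M$-th roots of unity. Hence $t'(\iota x)=\delta_vt(x)$ on $E[M]$, for a unit $\delta_v$ modulo $M$.

Let $\iota$ raise the Weil pairing to the power $w$. Pairing $\tau x-x$ with $x$ gives
\begin{equation}\label{eq:delta}
(n_v'/c)\,\delta_v^2\equiv w\,(n_v/c)\pmod M .
\end{equation}
Call $(n_v,n_v',\delta_v)$ the type of $v$. Apply Proposition~\ref{prop:det} to $\delta_v^{-1}\iota|_{E[M]}$. Since $\min(n_v,n_v')\ge c$, it shows that there are at most $32d/N$ places of any given type.

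The curve $E$ has a bad place. If $M\ge4$ there, we get $N\le32d$. Otherwise $N\le3n_v\le3d$. So $N\le32d$ in either case.

A bad place with $n_v,n_v'\le48$ has $M\ge4$. By \eqref{eq:delta}, such places have at most $48^2\cdot2^{\omega(N)+1}$ types, where $\omega(N)$ counts the prime divisors of $N$. For $N\ge N_0$ they therefore number at most $d/24$. At most $2d/48$ further places are bad for $E$.

For a semistable curve with separable $j$-map and $s$ bad places, Szpiro's inequality \cite[Thm~0.1]{PS00} reads $d\le6(2b-2+s)$. Thus $d\le12b+d/2$. This gives $d\le24b$ and $N\le768b$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Fix $b$ and $N\ge N_0$. Suppose that pairs as in Proposition~\ref{prop:linear} exist over curves of genus $b$ in infinitely many characteristics. Then there is an $N$-congruent pair, not isogenous over $\Kbar$, over a curve of genus $b$ in characteristic zero.
\end{lemma}

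\begin{proof}
Take such pairs in characteristics tending to infinity, and embed the base curves by line bundles of degree $2b+1$. The Hodge bundles have degree at most $2b$. By Riemann--Roch we can choose short Weierstrass equations whose coefficients are functions of bounded degree.

The scheme $\mathrm{Isom}(E[N],F[N])$ is finite over the affine $\Z[1/6N]$-scheme of pairs of nonsingular equations. So the coordinates of the congruences also have bounded degree. All the data are thus given by boundedly many polynomials of bounded degree.

Over a nonprincipal ultraproduct of the constant fields, which has characteristic zero, these polynomials define a curve of genus $b$ and an $N$-congruent pair. For each modular polynomial $\Phi_n$, the condition $\Phi_n(j(E),j(F))\ne0$ holds for every pair in the sequence. It therefore holds in the ultraproduct.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

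\begin{proof}[Proof of Theorem \ref{thm:cubic}]
The curve $B$, the pair, and the congruence are defined over a finitely generated subfield of $k$. Embed it into $\C$. This preserves the genus, nonisotriviality, and the conditions $\Phi_n(j(E),j(F))\ne0$. Now apply Proposition~\ref{prop:genus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $E$ and $F$ are isogenous over $\Kbar$, both assertions follow from Proposition~\ref{prop:twist}. Otherwise Theorem~\ref{thm:cubic} applies. For a prime $N>20000$ it gives
\[
b>N^3/300000>N^2/24>g(\Xns(N)).
\]
For general $N$ it gives $b\gg N^3/\log^2N$, which implies (ii) for $N\ge N_0$. The converse is Proposition~\ref{prop:examples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
If $E$ and $F$ are isogenous over $\Kbar$, Proposition~\ref{prop:twist} gives the bounds of Theorem~\ref{thm:main} in every characteristic, and these imply (i).

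Otherwise extend the constants to $\bar k$. Up to a purely inseparable isogeny, which preserves semistability and the $N$-torsion, we may assume that both $j$-maps are separable \cite[\S6.1]{Saj26}. Proposition~\ref{prop:linear} proves (i).

In particular, only finitely many $N$ occur for a given $b$. By Lemma~\ref{lem:transfer}, if $p$ is large in terms of $b$, each of them also occurs in genus $b$ in characteristic zero, for a pair which is not isogenous over $\Kbar$. Theorems \ref{thm:main} and \ref{thm:cubic} then prove (ii).
\end{proof}

Finally we justify the stated order of $C(b,p)$ for $p=1$ and for large $p$. The inequality $\varphi(N)\gg N/\log\log N$ turns $b\gg N\varphi(N)$ into $N\ll\sqrt{b\log\log b}$. In the other direction, take $N$ to be the largest odd multiple of the product of the odd primes below $\frac15\log b$ with $1+N\varphi(N)\le b$. Mertens' theorem gives $N\gg\sqrt{b\log\log b}$, and Proposition~\ref{prop:examples} supplies a semistable exceptional pair of level $N$ in genus at most $b$.

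\begin{thebibliography}{DLM22}
\bibitem[Abr96]{Abr96} D. Abramovich, A linear lower bound on the gonality of modular curves, \emph{Int. Math. Res. Not.} 1996, no.~20, 1005--1011.
\bibitem[BT16]{BT16} B. Bakker and J. Tsimerman, $p$-torsion monodromy representations of elliptic curves over geometric function fields, \emph{Ann. of Math.} 184 (2016), 709--744.
\bibitem[CS25]{CS25} A. C. Cojocaru and F. Saia, Effective surjectivity of Galois representations of products of elliptic curves over function fields, with an appendix with B. Bakker, arXiv:2510.20910.
\bibitem[DR73]{DR73} P. Deligne and M. Rapoport, Les sch\'emas de modules de courbes elliptiques, Lecture Notes in Math. 349, Springer, 1973.
\bibitem[DLM22]{DLM22} V. Dose, G. Lido and P. Mercuri, Automorphisms of Cartan modular curves of prime and composite level, arXiv:2005.09009.
\bibitem[Edi98]{Edi98} B. Edixhoven, Special points on the product of two modular curves, \emph{Compositio Math.} 114 (1998), 315--328.
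\bibitem[GG26]{GG26} Z. Gao and K. Gu, Uniformity in rational torsion and small points on abelian varieties, arXiv:2608.22285.
\bibitem[HS88]{HS88} M. Hindry and J. H. Silverman, The canonical height and integral points on elliptic curves, \emph{Invent. Math.} 93 (1988), 419--450.
\bibitem[KS98]{KS98} E. Kani and W. Schanz, Modular diagonal quotient surfaces, \emph{Math. Z.} 227 (1998), 337--366.
\bibitem[KM88]{KM88} M. A. Kenku and F. Momose, Automorphism groups of the modular curves $X_0(N)$, \emph{Compositio Math.} 65 (1988), 51--80.
\bibitem[Kim03]{Kim03} H. Kim, Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$, with Appendix~2 by H. Kim and P. Sarnak, \emph{J. Amer. Math. Soc.} 16 (2003), 139--183.
\bibitem[LY26]{LY26} N. Looper and J. W. Yap, Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.
\bibitem[Maz77]{Maz77} B. Mazur, Rational points on modular curves, Lecture Notes in Math. 601, Springer, 1977, 107--148.
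\bibitem[Maz78]{Maz78} B. Mazur, Rational isogenies of prime degree, \emph{Invent. Math.} 44 (1978), 129--162.
\bibitem[PS00]{PS00} J. Pesenti and L. Szpiro, In\'egalit\'e du discriminant pour les pinceaux elliptiques \`a r\'eductions quelconques, \emph{Compositio Math.} 120 (2000), 83--117.
\bibitem[Saj26]{Saj26} F. Sajadi, Frey--Mazur theorem for semistable elliptic curves over function fields, arXiv:2610.21529.
\bibitem[Shi71]{Shi71} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.
\bibitem[Sil94]{Sil94} J. H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.
\end{thebibliography}

\end{document}
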